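\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\defn}[1]{\textit{#1}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{{\tiny\tt arXiv:#1}}}
\newcommand{\lpp}{(\!(}
\newcommand{\rpp}{)\!)}
\let\lbb\llbracket
\let\rbb\rrbracket
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\brk}{brk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\viol}{viol}

\title{An exponential gap between rank and border rank}
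\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bik, Draisma, Eggermont, and Snowden proved that, for a large class of ranks on forms, the rank is bounded by a function of the border rank that does not involve the number of variables. For complexity theory one would like this function to be polynomial in the border rank and the degree. We show that this fails for sums of squares: there are forms of degree $d$ that are limits of sums of six squares, but are not sums of fewer than $2^{d^{\Omega(1)}}$ squares. The poles needed to realize these limits are exponentially large too. Similar gaps hold for sums of $k$th powers and for degree-restricted strength. The main ingredient is a partial matrix whose missing entries form few rectangles, which can be approximated by matrices of rank one, and whose exact completions all have exponentially large rank.
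\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero. Many measures of the complexity of a form $f \in \Sym^d(V)$ are ranks: one fixes a closed cone $Z(V) \subset \Sym^d(V)$, functorial in $V$, and counts how many elements of $Z(V)$ must be added to obtain $f$. Allowing limits gives the corresponding border rank. Polynomial equations detect only border rank, and so it matters how far apart the two can be. This is the \defn{de-bordering} problem. Its analog for circuits is what stands between Valiant's conjecture and the conjecture of Mulmuley and Sohoni; see \cite{dl} for a survey.

Bik, Draisma, Eggermont, and Snowden \cite[Theorem~8.3]{bdes} showed that de-bordering is always possible: for every $Z$ there is a function $\Phi$, independent of $V$, such that border rank $r$ implies rank at most $\Phi(r)$. Their proof is not effective, and they raise the problem of bounding $\Phi$. In the applications to complexity the degree grows, and the bound one wants is polynomial in $r$ and $d$. Such a bound does hold for strength, and it is a well-known open problem for Waring rank. In this paper we show that for other standard ranks there is no polynomial or quasi-polynomial bound, even when $r$ is an absolute constant.

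\subsection{Sums of squares}

Take $d=2e$, and let $Z(V)$ be the set of squares of forms of degree $e$. We write $\rk(f)$ and $\brk(f)$ for the resulting rank and border rank. Thus $\rk(f)$ is the least number of squares with sum $f$. Our main result is:

\begin{theorem} \label{thm:main}
There is an absolute constant $c>0$ such that, for every sufficiently large $e$, there is a form $f$ of degree $2e$ with
\begin{displaymath}
\brk(f) \le 6, \qquad \rk(f) \ge 2^{e^c}.
\end{displaymath}
\end{theorem}

One can take $c=1/155$; we have not tried to optimize this.

The second uniformity theorem for ranks in \cite[Theorem~1.2]{bdes} says that a form of border rank $\le r$ is a limit of $r$ terms with poles of order at most a constant $\sigma_{Z,r}$. This constant must also be exponentially large, and extra terms are of little help in reducing it.

\begin{theorem} \label{thm:poles}
Let $f$ be as in Theorem~\ref{thm:main}, and suppose that
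\begin{displaymath}
f = \lim_{t \to 0} \frac{1}{t^s} \sum_{i=1}^r y_i(t),
\end{displaymath}
where the $y_i(t)$ are $K\lbb t \rbb$-points of $Z(V)$. Then $r(s+1) \ge 2^{e^c}$. In particular, $\sigma_{Z,6} \ge 2^{e^c}/6-1$.
\end{theorem}

\subsection{Other ranks}

The same gap occurs in two larger families of ranks.

\begin{theorem} \label{thm:other}
There is an absolute constant $c'>0$ such that the following hold for all sufficiently large $e$.
\begin{enumerate}[(a)]
\item For every $d \ge 2e$, there is a form of degree $d$ that is a limit of sums of $3$ products $gh$ with $\deg(g)=e$ and $\deg(h)=d-e$, but is not a sum of fewer than $2^{e^{c'}}$ such products.
\item For every $k \ge 2$, there is a form of degree $ke$ that is a limit of sums of $18$ $k$th powers of forms of degree $e$, but is not a sum of fewer than $2^{e^{c'}}$ such powers.
\end{enumerate}
\end{theorem}

The rank in (b) is the subject of Waring's problem for polynomial rings \cite{fos}. The rank in (a) is the \defn{$e$-restricted strength} of \cite{ggil}. It is the least possible number of vertices in layer $e$ of a homogeneous algebraic branching program for the form. For non-commutative polynomials this number is the rank of a matrix \cite{nisan}, and so it cannot increase in a limit; this is why non-commutative branching programs can be de-bordered. Part (a) shows that in the commutative case it can jump from three to exponential.

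\subsection{Weighted forms}

We first construct our examples in polynomial rings whose variables have various positive degrees. Rank and border rank make sense there as well.

\begin{theorem} \label{thm:weighted}
For every sufficiently large $e$, there is a weighted polynomial ring in at most $e$ variables, and a form $F$ of degree $2e$ in it with coefficients in $\{0,1\}$, such that $F$ is a limit of sums of three products of two forms of degree $e$, and $\rk(F) \ge 2^{e^{1/155}}$.
\end{theorem}

Here the gap is exponential in a power of the number of variables too. This feature is lost on passing to the standard grading, where our forms involve a very large number of variables. We therefore do not separate any class of polynomial size circuits from its closure. Our results also leave open the case of Waring rank, and they do not concern the growth of $\Phi(r)$ for a fixed degree.

\subsection{Matrix completion} \label{ss:intro-completion}

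The gap comes from a statement in linear algebra. A \defn{completion problem} consists of a finite set $X$, a function $\omega \colon X \to \bZ$, and a list of pairs $(I_i,J_i)$ of subsets of $X$, subject to one condition. Call $(x,y) \in X \times X$ \defn{free} if it lies in one of the rectangles $I_i \times J_i$. The condition is that $(x,y)$ is free whenever $\omega(x)<\omega(y)$. A \defn{completion} is a matrix $M \in K^{X \times X}$ such that
\begin{displaymath}
M(x,y) = \begin{cases} 1 & \text{if $\omega(x)=\omega(y)$} \\ 0 & \text{if $\omega(x)>\omega(y)$} \end{cases}
\end{displaymath}
for all pairs $(x,y)$ that are not free.

The rank one matrix $(t^{\omega(x)-\omega(y)})$ satisfies these constraints in the limit $t \to 0$. It is easy to force exact completions to have rank $\ell$ with $\ell$ rectangles: let the free pairs be those above the diagonal of an $\ell \times \ell$ matrix. We need exponentially more.

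\begin{theorem} \label{thm:completion}
For every odd $m \ge 3$, there is a completion problem with at most $2^{14}m^{11}$ rectangles and $\log_2 |X| \le 17m^4$, all of whose completions have rank at least $2^{m-1}$.
\end{theorem}

\subsection{Overview of the proofs}

The argument has four steps.

\textit{Switches.} We construct $m$ matrices $T_1, \ldots, T_m$ that have large rank and are nearly equal as linear maps, but whose supports are separated by a cover of all the entries by few rectangles (Proposition~\ref{prop:switch}). The starting point is that $I$ and $I-J$, where $J$ is the all-ones matrix, have disjoint supports and differ by a matrix of rank one. The cover comes from an inconsistent system of parity equations: every assignment violates some equation.

\textit{Proof sketch of Theorem~\ref{thm:completion}.} The function $\omega$ is an $m$-bit integer. To compare two such integers one must locate the first bit in which they differ, and a few rectangles cannot do this. We append an index for the switch to each row and column, and use the support of $T_j$ to signal that the first difference is in position $j$. As the $T_j$ are nearly equal, they assemble into a block matrix of small rank. Its entrywise product with any completion is block triangular, and so has large rank.

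\textit{Proof sketch of Theorem~\ref{thm:weighted}.} We attach a monomial to each row and column, and choose the degrees so that the monomial of a non-free pair splits into two halves of equal degree in only one way. An expression as a sum of $r$ squares then gives a completion of rank $\le r$. In the other direction, the rank one approximation is a single product. Its poles lie in an ideal with one generator for each rectangle, and we cancel all of them with two more products.

\textit{The standard grading.} Finally, we replace the weighted variables by power sums in disjoint sets of variables. The small subalgebra theorem shows that this preserves the lower bound.

\subsection{Connections to other work}

Several effective de-bordering theorems are known. The strength of a form of degree $d$ is at most $d-1$ times the codimension of its singular locus \cite{klp}, and hence at most $2(d-1)$ times its border strength. See \cite{bdlz} for partition rank and for other fields. Border Waring rank $r$ implies Waring rank at most $d \cdot 2^{O(r)}$ \cite{dgijl}, and indeed at most $d \cdot r^{O(\sqrt{r})}$ \cite{shpilka}.

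In the other direction, strength can exceed border strength \cite{bbov}, already when the latter is two \cite{bd}. We take from these papers the idea of treating forms of high strength as independent variables. For determinantal complexity, a gap of almost a factor of two is proved in \cite{sheshadri}. Limits are known to be very powerful in two inhomogeneous models: branching programs of width two \cite{biz}, and depth three circuits with two product gates \cite{kumar}. Those models cannot compute all polynomials exactly, and the approximations use products of degree much larger than that of the limit. We know of no earlier gap, for a standard rank of the kind considered in \cite{bdes}, that is superpolynomial in the border rank and the degree.

Our proof of Theorem~\ref{thm:completion} borrows from complexity theory. The use of entrywise products is a standard way to bound Haemers' minimum rank \cite{haemers, peeters}. Switches are a refinement of the matrices in Razborov's rank method \cite{razborov}. Such matrices were obtained from Nullstellensatz degree bounds by Pitassi and Robere \cite{pr}, and by de Rezende et al.\ \cite{dr}, whose use of equality patterns and exponentially large weights suggested our construction. Lemma~\ref{lem:measures} is a variant of the degree bound for Tseitin's equations \cite{grigoriev}. The cancellation in Lemma~\ref{lem:limit} is modeled on McCullough's ideals of large projective dimension \cite{mccullough}.

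\subsection{Notation}

We use $\rank$ for matrices and $\rk$ for forms. We also write:
\begin{description}[align=right,labelwidth=2cm,leftmargin=!]
\item [$K$] an algebraically closed field of characteristic~0
\item [{$[n]$}] the set $\{1, \ldots, n\}$
\item [$A_e$] the degree $e$ piece of a graded ring $A$
\item [$A_+$] the ideal generated by the forms of positive degree in $A$
\item [$M \circ T$] the entrywise product of two matrices
\end{description}
A \defn{rectangle} in $X \times X$ is a product of two subsets of $X$.

\section{Background on weighted polynomial rings} \label{s:bg}

\subsection{Ranks and limits}

A \defn{weighted polynomial ring} is a ring $A=K[p_1, \ldots, p_n]$ graded by giving each variable a positive integer degree. Its homogeneous elements are called forms. The grading is \defn{standard} if all variables have degree one. For $F \in A_{2e}$, we let $\rk(F)$ be the least $r$ such that $F$ is a sum of $r$ squares of elements of $A_e$. We say that $F$ is a \defn{limit} of elements of a set if it lies in the Zariski closure of the set, and we let $\brk(F)$ be the least $r$ such that $F$ is a limit of forms of rank $\le r$.

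We will use two simple facts. First, if $F(t)$ is a polynomial in $t$ with coefficients in $A_{2e}$, then $F(0)$ is a limit of the forms $F(t)$ with $t \ne 0$. Second, any quadratic form in $r$ elements of $A_e$ is a sum of $r$ squares. In particular, a product of two elements of $A_e$ is a sum of two squares.

\subsection{Passing to the standard grading}

The following theorem of Ananyan and Hochster is the only substantial outside result that we use.

\begin{theorem}[{\cite[Corollary~B]{ah}}] \label{thm:ah}
Given $n$ and $D$, there is an integer $B$ such that any $n$ forms of positive degree at most $D$ in a standard graded polynomial ring over $K$ lie in a subalgebra generated by a regular sequence of at most $B$ forms.
\end{theorem}

Let $A=K[p_1, \ldots, p_n]$ be a weighted polynomial ring. For $N \ge 1$, let $S$ be the standard graded polynomial ring in variables $x_{i,j}$ with $i \in [n]$ and $j \in [N]$. Define a graded homomorphism
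\begin{displaymath}
\iota \colon A \to S, \qquad \iota(p_i)=\sum_{j=1}^N x_{i,j}^{\deg(p_i)}.
\end{displaymath}

\begin{proposition} \label{prop:transfer}
Fix $A$ and integers $R$ and $D$, and let $N$ be sufficiently large. For any $R$ forms in $S$ of positive degree at most $D$, there is a graded subalgebra $C \subset S$ containing these forms and $\iota(A)$, and a graded homomorphism $\pi \colon C \to A$ such that $\pi \circ \iota$ is the identity.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:ah} to the given forms together with the $\iota(p_i)$. We obtain a subalgebra $C=K[y_1, \ldots, y_b]$, where the $y$'s are algebraically independent forms of positive degree and $b \le B$, with $B$ depending only on $A$, $R$, and $D$. Suppose $N>B$.

We claim that the $\iota(p_i)$ are linearly independent in $C_+/C_+^2$. If not, some non-trivial homogeneous linear combination $P$ of them lies in $C_+^2$. It is non-zero, so it has degree $\delta \ge 2$. The partial derivatives of $P$ lie in the ideal of $S$ generated by the $y$'s, which has height at most $B$. But for some $i$ these derivatives include non-zero multiples of $x_{i,1}^{\delta-1}, \ldots, x_{i,N}^{\delta-1}$, which generate an ideal of height $N$. This proves the claim.

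Extend the $\iota(p_i)$ to a list of $b$ forms giving a basis of $C_+/C_+^2$. These forms generate $C$, and they are algebraically independent since $C$ has transcendence degree $b$. Let $\pi$ send $\iota(p_i)$ to $p_i$ and the other members of the list to zero.
\end{proof}

\section{Switches} \label{s:switch}

\subsection{Statement of results}

Fix an odd integer $m=2D+1 \ge 3$, and put $q=8m(m-1)$. This section is devoted to the following construction.

\begin{proposition} \label{prop:switch}
There is a set $Y$ of cardinality $q^{2m(m-1)}$, subsets $B_1, \ldots, B_m$ of $Y \times Y$, and matrices $T_1, \ldots, T_m \in K^{Y \times Y}$, with $T_1 \ne 0$, such that:
\begin{enumerate}[(a)]
\item The $B_j$ cover $Y \times Y$, and each is a union of at most $mq^4$ rectangles.
\item The entries of $T_j$ vanish on $B_i$ for all $i \ne j$.
\item The linear maps $T_j$ agree on a subspace $W \subset K^Y$ with $2^m \codim(W) \le \rank(T_1)$.
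\end{enumerate}
\end{proposition}

We call such a collection of data a \defn{switch}. We first produce $m$ signed measures with disjoint supports and the same low order moments, and then turn them into matrices.

\subsection{Parity equations on a grid}

Consider the $m \times m$ grid graph. Let $G$ be its set of vertices, let $G_1, \ldots, G_m \subset G$ be its rows, and let $E$ be its set of edges. Thus $|E|=2m(m-1)$ and $q=4|E|$. We identify subsets with their indicator vectors over $\bF_2$. Let $\partial \colon \bF_2^E \to \bF_2^G$ send an edge to the sum of its endpoints. Since the graph is connected, the image of $\partial$ consists of the subsets of even cardinality. The transpose $\delta$ of $\partial$ sends $U \subset G$ to the set of edges with exactly one endpoint in $U$, and its image is the orthogonal complement of $\ker(\partial)$.

Fix a vertex $v_0$. For $z \in \bF_2^E$, put
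\begin{displaymath}
\viol(z) = \partial z + \{v_0\}.
\end{displaymath}
This is the set of vertices at which the equation $\partial z=\{v_0\}$ is violated. It has odd cardinality, and so is never empty. Each subset of odd cardinality equals $\viol(z)$ for $z$ in exactly one coset of $\ker(\partial)$.

\begin{lemma} \label{lem:grid}
Suppose $U \subset G$ satisfies $|\delta U| \le D$. Then either $U$ or its complement meets every row in at most $D$ vertices.
\end{lemma}

\begin{proof}
Call a row or column clean if none of its edges is in $\delta U$. A clean row or column is either contained in $U$ or disjoint from it. Since $m>D$ there is a clean row; passing to the complement if necessary, assume it is disjoint from $U$. Every clean column meets this row, and so is disjoint from $U$. At most $D$ columns are not clean, and the lemma follows.
\end{proof}

\begin{lemma} \label{lem:measures}
There are functions $\nu_1, \ldots, \nu_m \colon \bF_2^E \to K$ such that:
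\begin{enumerate}[(a)]
\item If $\nu_j(z) \ne 0$ then $\viol(z) \subset G_j$.
\item We have $\sum_z \nu_j(z)=1$.
\item If $\varphi \colon \bF_2^E \to K$ depends on at most $D$ coordinates, then $\sum_z \nu_j(z) \varphi(z)$ is independent of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cO_j$ be the set of odd subsets of $G_j$. It is a coset of the group of even subsets of $G_j$. Two subsets $U,U' \subset G_j$ define the same character $P \mapsto (-1)^{|U \cap P|}$ of this group only if they are equal or complementary, and they cannot be complementary if both have cardinality $\le D$. The functions $P \mapsto (-1)^{|U \cap P|}$ on $\cO_j$, for $U \subset G_j$ with $|U| \le D$, are therefore linearly independent. We can thus choose $\mu_j \colon \cO_j \to K$ such that
\begin{equation} \label{eq:mu}
\sum_{P \in \cO_j} \mu_j(P) (-1)^{|U \cap P|} = 1 \qquad \text{for all $U \subset G_j$ with $|U| \le D$.}
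\end{equation}
Put $\nu_j(z)=\mu_j(\viol(z))/|\ker(\partial)|$ if $\viol(z) \subset G_j$, and $\nu_j(z)=0$ otherwise. Then (a) holds, and (b) is the case $U=\varnothing$ of \eqref{eq:mu}.

It suffices to prove (c) for $\varphi(z)=(-1)^{S \cdot z}$ with $S \subset E$ and $|S| \le D$. If $S$ is not orthogonal to $\ker(\partial)$, then $\varphi$ sums to zero on every coset of $\ker(\partial)$. As $\nu_j$ is constant on these cosets, the sum in (c) is zero for all $j$. Otherwise $S=\delta U$ for some $U \subset G$. By Lemma~\ref{lem:grid}, we may choose $U$ so that $|U \cap G_j| \le D$ for all $j$. We have $S \cdot z = U \cdot \viol(z) + U \cdot \{v_0\}$, and so \eqref{eq:mu}, applied to $U \cap G_j$, gives
\begin{displaymath}
\sum_z \nu_j(z) \varphi(z) = (-1)^{U \cdot \{v_0\}} \sum_{P \in \cO_j} \mu_j(P) (-1)^{|U \cap P|} = (-1)^{U \cdot \{v_0\}}.
\end{displaymath}
This does not depend on $j$.
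\end{proof}

\subsection{Proof of Proposition~\ref{prop:switch}}

Let $Y=[q]^E$. For $a,b \in Y$, let $z(a,b) \in \bF_2^E$ be the set of edges at which $a$ and $b$ differ. Define
\begin{displaymath}
B_j = \{ (a,b) \mid \viol(z(a,b)) \cap G_j \ne \varnothing \}, \qquad
T_j(a,b) = (-1)^{|z(a,b)|} \nu_j(z(a,b)).
\end{displaymath}
The $B_j$ cover $Y \times Y$ since $\viol(z)$ is never empty. Whether a given vertex $v$ lies in $\viol(z(a,b))$ depends only on the values of $a$ and $b$ on the at most four edges at $v$. Once those values of $a$ are fixed, it is a condition on $b$ alone. Thus each of the $m$ vertices of $G_j$ contributes at most $q^4$ rectangles to $B_j$. This proves (a), and (b) follows from Lemma~\ref{lem:measures}(a).

To prove (c), we diagonalize the $T_j$. Let $I$ and $J$ be the $q \times q$ identity and all-ones matrices. The matrix $I-J$ has entries $0$ on the diagonal and $-1$ elsewhere. Regarding the coordinates $z_{\epsilon}$ as the integers $0$ and $1$, we therefore have
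\begin{displaymath}
T_j = \sum_{z \in \bF_2^E} \nu_j(z) \bigotimes_{\epsilon \in E} (I - z_{\epsilon} J)
\end{displaymath}
as operators on $K^Y=(K^q)^{\otimes E}$. Write $K^q=L_0 \oplus L_1$, where $L_0=\ker(J)$ and $L_1$ is the line on which $J$ acts by $q$. For $S \subset E$, let $L_S \subset K^Y$ be the tensor product with $L_1$ in the positions of $S$ and $L_0$ elsewhere. Then $K^Y$ is the direct sum of the $L_S$, and $T_j$ acts on $L_S$ by the scalar
\begin{displaymath}
\sum_z \nu_j(z) \prod_{\epsilon \in S} (1-qz_{\epsilon}).
\end{displaymath}
By Lemma~\ref{lem:measures}, this is $1$ when $S$ is empty, and is independent of $j$ when $|S| \le D$. Hence the $T_j$ agree on $W=\bigoplus_{|S| \le D} L_S$, and
\begin{displaymath}
\frac{\rank(T_1)}{|Y|} \ge \Big(1-\frac{1}{q}\Big)^{|E|} \ge 1-\frac{|E|}{q} = \frac{3}{4}.
\end{displaymath}
Since $\dim(L_S)=(q-1)^{|E|-|S|}$, the ratio $\codim(W)/|Y|$ is the probability that more than $D$ edges are chosen when each is chosen independently with probability $1/q$. Thus
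\begin{displaymath}
\frac{\codim(W)}{|Y|} \le \binom{|E|}{D+1} q^{-(D+1)} \le 4^{-(D+1)} = 2^{-m-1}.
\end{displaymath}
The last two inequalities give (c). \qed

\section{Completions of large rank} \label{s:completion}

In this section we prove Theorem~\ref{thm:completion}. Fix an odd $m \ge 3$ and a switch as in Proposition~\ref{prop:switch}.

\subsection{The completion problem}

Order $\{0,1\}^m$ lexicographically. For $j \in [m]$, define two sets of pairs of elements of $\{0,1\}^m$:
\begin{align*}
\Lambda_j &= \{ (\xi,\eta) \mid \text{$\xi_i=\eta_i$ for all $i<j$, $\xi_j=1$, and $\eta_j=0$} \}, \\
C_j &= \{ (\xi,\eta) \mid \text{$\xi \ne \eta$ and $(\xi,\eta) \notin \Lambda_j$} \}.
\end{align*}
The $\Lambda_j$ partition the set of pairs with $\xi>\eta$. A pair lies in $C_j$ if and only if one of the following holds:
\begin{itemize}
\item $\xi_i \ne \eta_i$ for some $i<j$;
\item $\xi_j=0$ and $\eta_j=1$; or
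\item $\xi_j=\eta_j$, and $\xi_i \ne \eta_i$ for some $i>j$.
\end{itemize}
Thus $C_j$ is a union of $2(j-1)+1+4(m-j) \le 4m$ rectangles.

Let $X=\{0,1\}^m \times Y$, and put $\omega(\xi,a)=\sum_i 2^{m-i} \xi_i$. We declare the pair $((\xi,a),(\eta,b))$ to be free if there is some $j$ with
\begin{displaymath}
(\xi,\eta) \in C_j \quad \text{and} \quad (a,b) \in B_j.
\end{displaymath}
The free pairs form a union of at most $m \cdot 4m \cdot mq^4 \le 2^{14} m^{11}$ rectangles, and we have $\log_2|X| \le m+2m^2q \le 17m^4$. If $\xi<\eta$ then $(\xi,\eta)$ lies in every $C_j$, while any $(a,b)$ lies in some $B_j$. Hence all pairs with $\omega(x)<\omega(y)$ are free, and we have a completion problem.

\subsection{Proof of Theorem~\ref{thm:completion}}

We view $X \times X$ matrices as $2^m \times 2^m$ arrays of $Y \times Y$ blocks. Let $T$ be the matrix whose $(\xi,\eta)$ block is $T_j$ if $(\xi,\eta) \in \Lambda_j$, and is $T_1$ if $\xi \le \eta$. Put $\tau=\rank(T_1)>0$.

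\begin{lemma} \label{lem:small}
We have $\rank(T) \le 2\tau$.
\end{lemma}

\begin{proof}
Let $T'$ be the matrix with all blocks equal to $T_1$; it has rank $\tau$. Every block of $T-T'$ annihilates $W$, so $T-T'$ annihilates $W^{\oplus 2^m}$. Its rank is thus at most $2^m \codim(W) \le \tau$.
\end{proof}

\begin{lemma} \label{lem:large}
If $M$ is a completion then $\rank(M \circ T) \ge 2^m \tau$.
\end{lemma}

\begin{proof}
No entry in a diagonal block is free, since $(\xi,\xi)$ is in no $C_j$. These entries of $M$ are therefore all~$1$, and each diagonal block of $M \circ T$ equals $T_1$.

Now suppose $\xi>\eta$, say $(\xi,\eta) \in \Lambda_j$, and suppose $T_j(a,b) \ne 0$. Then $(a,b) \notin B_i$ for $i \ne j$, while $(\xi,\eta) \notin C_j$. Thus the pair $((\xi,a),(\eta,b))$ is not free, and $M$ vanishes there. It follows that the $(\xi,\eta)$ block of $M \circ T$ is zero. So $M \circ T$ is block triangular, with $2^m$ diagonal blocks of rank $\tau$.
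\end{proof}

The matrix $M \circ T$ is a submatrix of $M \otimes T$. The two lemmas therefore give
\begin{displaymath}
2^m \tau \le \rank(M \circ T) \le \rank(M) \cdot \rank(T) \le 2\tau \cdot \rank(M),
\end{displaymath}
and so $\rank(M) \ge 2^{m-1}$. \qed

\section{From matrices to forms} \label{s:forms}

\subsection{Statement of results}

We say that a completion problem is \defn{separated} if each $x \in X$ is determined by the set $\{i \mid x \in I_i\}$, and also by the set $\{i \mid x \in J_i\}$.

\begin{proposition} \label{prop:forms}
Suppose given a separated completion problem with $\ell \ge 2$ rectangles, and let $e \ge 7\ell^{14}$. Then there is a weighted polynomial ring $A$ in at most $e$ variables and a form $F \in A_{2e}$ with coefficients in $\{0,1\}$ such that:
\begin{enumerate}[(a)]
\item $F$ is a limit of sums of three products of two elements of $A_e$.
\item If $F$ is a sum of $r$ squares of elements of $A_e$, then there is a completion of rank $\le r$.
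\end{enumerate}
\end{proposition}

We first construct a form $F_0$ for which the three products split the degree in three different ways. We then multiply by a monomial to make all three splittings balanced. Throughout this section, $k=\ell-1$ and the rectangles are indexed by $0 \le i \le k$.

\subsection{The monomials}

We begin with a grading by $\bZ^7$. Introduce variables $u$, $v$, $\alpha_i$, and $\beta_i$, for $0 \le i \le k$, with
\begin{align*}
\deg(\alpha_i) &= (1,0,k-i,0,i,0,0), & \deg(u) &= (0,0,1,0,0,0,0), \\
\deg(\beta_i) &= (0,1,0,i,k-i,0,0), & \deg(v) &= (0,0,0,1,0,0,0).
\end{align*}
For $x,y \in X$, we also introduce padding variables $\gamma_x$ and $\gamma'_y$, with
\begin{align*}
\deg(\gamma_x) &= (0,0,0,0,0,1,0) + \sum_{i \colon x \notin I_i} \deg(\alpha_i), \\
\deg(\gamma'_y) &= (0,0,0,0,0,0,1) + \sum_{i \colon y \notin J_i} \deg(\beta_i).
\end{align*}
Padding variables of the same degree are taken to be equal. Define monomials
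\begin{displaymath}
a_x = \gamma_x \prod_{i \colon x \in I_i} \alpha_i, \qquad
b_y = \gamma'_y \prod_{i \colon y \in J_i} \beta_i, \qquad
\mu_{x,y} = u^k v^k a_x b_y.
\end{displaymath}
The $\mu_{x,y}$ are distinct, as the problem is separated. The $a_x$ all have the same degree, as do the $b_y$. Put
\begin{displaymath}
d_0=\deg(\mu_{x,y}), \qquad d_1=\deg(a_x), \qquad d_2=\deg(u^i v^{k-i} \alpha_i \beta_i), \qquad d_3=\deg(v^{k+1}).
\end{displaymath}
None of these depends on $x$, $y$, or $i$. Explicitly,
\begin{align*}
d_0 &= (\ell,\ \ell,\ k+k\ell/2,\ k+k\ell/2,\ k\ell,\ 1,\ 1), & d_2 &= (1,1,k,k,k,0,0), \\
d_1 &= (\ell,\ 0,\ k\ell/2,\ 0,\ k\ell/2,\ 1,\ 0), & d_3 &= (0,0,0,\ell,0,0,0).
\end{align*}

\begin{lemma} \label{lem:divisors}
Suppose $(x,y)$ is not free. Then $a_x$ is the only monomial dividing $\mu_{x,y}$ whose degree is $d_1$, $d_2$, or $d_3$.
\end{lemma}

\begin{proof}
A divisor of degree $d_1$ contains $\gamma_x$ and not $\gamma'_y$, by the last two coordinates. By the first coordinate, it then contains every $\alpha_i$ with $x \in I_i$. It is thus divisible by $a_x$, and so equals $a_x$.

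A divisor of degree $d_2$ contains no padding variable. By the first two coordinates it contains exactly one $\alpha_i$ and exactly one $\beta_j$, and by the fifth we have $i=j$. This means $(x,y) \in I_i \times J_i$, contrary to assumption.

A divisor of degree $d_3$ can involve no variable other than $v$, and $v^{k+1}$ does not divide $\mu_{x,y}$.
\end{proof}

We now pass to a grading by $\bZ$, replacing each vector $(n_1, \ldots, n_7)$ by $\sum_h n_h \ell^{2(h-1)}$. We keep the notation $d_0, \ldots, d_3$. The coordinates of these four vectors, and hence of the degree of any divisor of $\mu_{x,y}$, lie in $\{0, \ldots, \ell^2-1\}$. Lemma~\ref{lem:divisors} therefore remains true for the new grading. All variables now have positive degree, and
\begin{displaymath}
0 < d_0, d_1, d_2, d_3 < \Delta, \qquad \text{where $\Delta=\ell^{14}$.}
\end{displaymath}

\subsection{A limit of three products}

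Put
\begin{displaymath}
F_0 = \sum_{\omega(x)=\omega(y)} \mu_{x,y}.
\end{displaymath}
Below, $O(t)$ denotes a form with coefficients in $tK[t]$.

\begin{lemma} \label{lem:limit}
There are forms $P_h$ and $Q_h$ of degrees $d_h$ and $d_0-d_h$, for $h=1,2,3$, with coefficients in $K[t,t^{-1}]$, such that
\begin{displaymath}
P_1Q_1 - P_2Q_2 + P_3Q_3 = F_0 + O(t).
\end{displaymath}
\end{lemma}

\begin{proof}
Let
\begin{displaymath}
P_1 = \sum_{x \in X} t^{\omega(x)} a_x, \qquad Q_1 = u^kv^k \sum_{y \in X} t^{-\omega(y)} b_y.
\end{displaymath}
The terms of $P_1Q_1$ with a pole are those with $\omega(x)<\omega(y)$. Such a pair is free, so $a_xb_y$ is divisible by some $\alpha_i\beta_i$. Choosing one such $i$ for each pair, we can write
\begin{equation} \label{eq:poles}
P_1Q_1 = u^kv^k \sum_{i=0}^k \alpha_i \beta_i H_i + F_0 + O(t),
\end{equation}
where $H_i$ is a form with coefficients in $K[t^{-1}]$ and $u^kv^k\alpha_i\beta_iH_i$ has degree $d_0$. Let $\theta=t^n$, where the positive integer $n$ exceeds the pole orders of all the $H_i$. Put
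\begin{displaymath}
P_2 = \sum_{i=0}^k \theta^i u^i v^{k-i} \alpha_i \beta_i, \qquad
Q_2 = \sum_{j=0}^k \theta^{-j} u^{k-j} v^j H_j.
\end{displaymath}
These are homogeneous of degrees $d_2$ and $d_0-d_2$, and
\begin{displaymath}
P_2Q_2 = \sum_{i,j} \theta^{i-j} u^{k+i-j} v^{k-i+j} \alpha_i \beta_i H_j.
\end{displaymath}
The terms with $i=j$ add up to the first term on the right side of \eqref{eq:poles}. The terms with $i>j$ are $O(t)$, by the choice of $n$. The terms with $i<j$ are divisible by $P_3=v^{k+1}$, and we write their sum as $P_3Q_3$. The identity follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forms}}

Adjoin five more variables $z_1$, $z_2$, $z_3$, $w$, and $w'$, with
\begin{displaymath}
\deg(z_h)=2\Delta-d_h, \qquad \deg(w)=e-2\Delta, \qquad \deg(w')=e-4\Delta+d_1+d_2+d_3-d_0.
\end{displaymath}
We have $\deg(z_h)>\Delta$, and $\deg(w')>2\Delta$ since $e \ge 7\Delta$. Let $A$ be the polynomial ring in all of our variables. The padding variables have distinct degrees less than $\Delta$, so $A$ has at most $\Delta+2\ell+7 \le e$ variables. Define
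\begin{displaymath}
F = ww'z_1z_2z_3 \cdot F_0.
\end{displaymath}
This has degree $2e$ and coefficients in $\{0,1\}$.

Multiply the identity of Lemma~\ref{lem:limit} by $ww'z_1z_2z_3$. The $h$th product acquires the factor $wz_hP_h$, which has degree $e$. This proves (a).

To prove (b), let $(x,y)$ be a pair that is not free, and factor $ww'z_1z_2z_3 \mu_{x,y}$ into two monomials of degree $e$. One of them is $w$ times a monomial of degree $2\Delta$. This last monomial cannot contain $w'$, or two of the $z_h$, as its degree would be too large. It must contain some $z_h$, since $d_0<2\Delta$. It is therefore $z_h$ times a divisor of $\mu_{x,y}$ of degree $d_h$. By Lemma~\ref{lem:divisors}, it is $z_1a_x$. Thus the two factors are
\begin{displaymath}
\hat{a}_x = wz_1a_x \qquad \text{and} \qquad \hat{b}_y = w'z_2z_3u^kv^kb_y.
\end{displaymath}

Now suppose $F=g_1^2+\cdots+g_r^2$ with $g_i \in A_e$. Write $g[\mu]$ for the coefficient of a monomial $\mu$ in $g$, and put
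\begin{displaymath}
M(x,y) = 2 \sum_{i=1}^r g_i[\hat{a}_x] \cdot g_i[\hat{b}_y]
\end{displaymath}
for all $x,y \in X$. This matrix has rank at most $r$. If $(x,y)$ is not free, then by the previous paragraph $M(x,y)$ is the coefficient of $\hat{a}_x\hat{b}_y$ in $F$. This coefficient is $1$ if $\omega(x)=\omega(y)$ and $0$ otherwise, and so $M$ is a completion. \qed

\subsection{Proof of Theorem~\ref{thm:weighted}}

Take the completion problem of Theorem~\ref{thm:completion}, and choose at most $17m^4$ subsets $I \subset X$ that separate the points of $X$. For each of them, add $(I,\varnothing)$ and $(\varnothing,I)$ to the list of rectangles. This does not change the free pairs, and gives a separated problem with $\ell \le 2^{15}m^{11}$. Let $m$ be the largest odd integer with $7(2^{15}m^{11})^{14} \le e$. Then $m$ grows like a constant times $e^{1/154}$, and so $m-1 \ge e^{1/155}$ for large $e$. Proposition~\ref{prop:forms} now supplies the required form, with $\rk(F) \ge 2^{m-1}$. \qed

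\section{Lower bounds for de-bordering} \label{s:main}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $F \in A_{2e}$ be as in Theorem~\ref{thm:weighted}, and let $c=1/155$. Choose $N$ as in Proposition~\ref{prop:transfer}, with $R=\lceil 2^{e^c} \rceil$ and $D=e$, and put $f=\iota(F)$. We have $\brk(F) \le 6$, and so $\brk(f) \le 6$, since $\iota$ is a graded homomorphism. Suppose $f=g_1^2+\cdots+g_r^2$ with $r<2^{e^c}$. Applying the homomorphism $\pi$ of the proposition gives $F=\pi(g_1)^2+\cdots+\pi(g_r)^2$, which is impossible. \qed

\subsection{Proof of Theorem~\ref{thm:poles}}

Let $y$ be a non-zero $K\lbb t \rbb$-point of $Z(V)$. Over an algebraic closure of $K\lpp t \rpp$ we can write $y=ag^2$, where $g$ has leading coefficient $1$ for some monomial order and $a$ is the leading coefficient of $y$. This determines $g$, which is therefore Galois invariant and has coefficients in $K\lpp t \rpp$. Rescale $g$ and $a$ by powers of $t$ so that $g=g_0+tg_1+\cdots$ with $g_i \in \Sym^e(V)$ and $g_0 \ne 0$. Then $a \in K\lbb t \rbb$, since $g_0^2 \ne 0$.

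The coefficient of $t^s$ in $y$ is thus a quadratic form in $g_0, \ldots, g_s$, and so is a sum of $s+1$ squares. Since $f$ is the coefficient of $t^s$ in $\sum_i y_i(t)$, we find $\rk(f) \le r(s+1)$. \qed

\subsection{Proof of Theorem~\ref{thm:other}}

As in the proof of Theorem~\ref{thm:main}, Proposition~\ref{prop:transfer} reduces both statements to finding examples in weighted polynomial rings.

(a) Let $e_0=\lfloor \sqrt{e}/2 \rfloor$, and let $F \in A_{2e_0}$ be as in Theorem~\ref{thm:weighted}. Put $\delta=d-2e$. Let $\lambda=e_0+1$ if $0<\delta \le e_0$, and let $\lambda=1$ otherwise. Multiply all degrees in $A$ by $\lambda$, so that $F$ has degree $2e_1$ with $e_1=\lambda e_0$. For large $e$ we have $e>2e_1$. Adjoin variables $p$ and $p'$ of degrees $e-e_1$ and $d-e-e_1$. Then $pp'F$ has degree $d$, and it is a limit of sums of three products of the required degrees.

Let $g,h \in A[p,p']$ have degrees $e$ and $d-e$. Write them as polynomials in $p$ and $p'$ over $A$:
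\begin{displaymath}
g=g_0+pg_1+p'g_2+pp'g_3+\cdots, \qquad h=h_0+ph_1+p'h_2+pp'h_3+\cdots.
\end{displaymath}
The coefficient of $pp'$ in $gh$ is $g_0h_3+g_1h_2+g_2h_1+g_3h_0$. Both $g_3$ and $h_3$ have negative degree, and so vanish. Both $g_1$ and $h_2$ have degree $e_1$. If $\delta=0$, the same is true of $g_2$ and $h_1$. If $\delta>0$ then $g_2=0$, because its degree $e_1-\delta$ is either negative or not divisible by $\lambda$. In all cases, the coefficient is a sum of four squares of elements of $A_{e_1}$. Thus if $pp'F$ is a sum of $r$ products of the required degrees, then $4r \ge \rk(F) \ge 2^{e_0^{1/155}}$. This proves (a) for any fixed $c'<1/310$.

(b) The case $k=2$ is Theorem~\ref{thm:main}, so let $k \ge 3$. Let $F \in A_{2e}$ be as in Theorem~\ref{thm:weighted}, and adjoin a variable $p$ of degree $e$. For $g \in A_e$ we have
\begin{displaymath}
k(k-1) p^{k-2} g^2 = \lim_{t \to 0} \frac{(p+tg)^k - 2p^k + (p-tg)^k}{t^2}.
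\end{displaymath}
Since $\brk(F) \le 6$, it follows that $p^{k-2}F$ is a limit of sums of $18$ $k$th powers. On the other hand, every form of degree $e$ in $A[p]$ is $g+ap$ with $g \in A_e$ and $a \in K$, and the coefficient of $p^{k-2}$ in its $k$th power is a scalar multiple of $g^2$. If $p^{k-2}F$ is a sum of $r$ such powers, then comparing coefficients of $p^{k-2}$ gives $r \ge \rk(F) \ge 2^{e^{1/155}}$. \qed

\end{document}
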